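\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{Remark}{Remark}
\newtheorem*{Example}{Example}

\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\hh}{\mathbb H}
\newcommand{\pp}{\mathbb P}
\newcommand{\cn}{\mathcal N}
\newcommand{\crr}{\mathcal R}
\newcommand{\cp}{\mathcal P}
\newcommand{\gdim}{\operatorname{gdim}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\area}{\operatorname{Area}}
\numberwithin{equation}{section}

\title{Minimal volume entropy of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that minimal volume entropy is a volume for hyperbolic groups: in dimension $n$, its $n$th power on a finite index subgroup is comparable to the index. For groups of cusped hyperbolic manifolds it is comparable to the hyperbolic volume. We also prove that presentation length grows linearly with the index for a torsion-free hyperbolic group with $H^2(G;\zz G)\ne0$, but not for all one-ended hyperbolic groups.
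\end{abstract}

\maketitle

\section{Introduction}

Suppose that $g$ is a piecewise Riemannian metric on a finite connected simplicial complex $Y$. The \emph{volume entropy} $\ent(Y,g)$ measures the exponential growth of balls in the universal cover $\widetilde Y$. It is the critical exponent of the series $\sum_{\gamma\in\pi_1Y}e^{-s\,d(y,\gamma y)}$. The \emph{minimal volume entropy} of $Y$ is
$$\omega(Y)=\inf_g\ \ent(Y,g)\vol(Y,g)^{1/\dim Y}.$$
If a group $G$ has a finite classifying space, let $n=\gdim(G)$ be the least dimension of one, and let $\omega(G)$ be the infimum of $\omega$ over the finite classifying spaces of dimension $n$.

Most work on $\omega(G)$ asks whether it vanishes. Bregman and Clay \cite{bc} settled this for free-by-cyclic groups and for two-dimensional right-angled Artin groups. Haulmark and Schreve \cite{hs} and Li \cite{li} settled it for the remaining right-angled Artin groups. Here we ask whether $\omega(G)^n$ behaves like a volume. If $H\le G$ has finite index and $\gdim(H)=n$, then lifting metrics gives
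\begin{equation}\label{e:upper}
\omega(H)^n\le [G:H]\,\omega(G)^n .
\end{equation}
We prove the opposite inequality, up to a constant, for hyperbolic groups.

\begin{Theorem}\label{t:main}
Let $G$ be a torsion-free hyperbolic group with $\gdim(G)=\cd(G)=n\ge2$. There is a constant $C$ so that every finite index subgroup $H$ satisfies
$$C^{-1}[G:H]\le \omega(H)^n\le C[G:H].$$
\end{Theorem}

The equality $\gdim(G)=\cd(G)$ is automatic unless $\cd(G)=2$. For free groups $\omega$ is known exactly \cite{kn,lim}, and the same conclusion holds. It follows that
$$\omega_\infty(G)=\inf_H\ \omega(H)^n/[G:H]$$
is positive. By \eqref{e:upper} it also satisfies $\omega_\infty(H)=[G:H]\,\omega_\infty(G)$, so it is a nonzero multiplicative volume on these groups.

Three sources of lower bounds for $\omega$ were available, and none gives Theorem \ref{t:main}. The fiber non-collapsing criterion of Babenko and Sabourau \cite{bs}, combined with uniform exponential growth as in \cite{bc,hs}, gives a bound which is the same for all $H$. Gromov's inequality for simplicial volume \cite{gromov}, combined with Mineyev's theorem \cite{mineyev}, gives linear growth for closed orientable manifolds with hyperbolic fundamental group, but it needs a real fundamental class. Finally, \cite{hs} detects $\omega>0$ by mod $p$ homology growth, which vanishes for many hyperbolic groups.

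\begin{Example}
Let $\phi$ be an atoroidal automorphism of a free group $F$, and let $G_m=F\rtimes_{\phi^m}\zz$. These groups are hyperbolic \cite{brinkmann} and two-dimensional. Their $L^2$-Betti numbers vanish and their Betti numbers over any field are bounded in $m$. If no eigenvalue of $\phi$ on $H_1(F)$ is a root of unity, then $H_2(G_m;\rr)=0$ for all $m$. Nevertheless, Theorem \ref{t:main} shows that $\omega(G_m)$ is comparable to $\sqrt m$.
\end{Example}

Theorem \ref{t:main} is the top degree case of the following statement. The collection $\cp$ is allowed to be empty, in which case $G$ is hyperbolic and the hypothesis reads $H^k(G;\zz G)\ne0$.

\begin{Theorem}\label{t:general}
Suppose that $G$ has a finite classifying space and is hyperbolic relative to a finite collection $\cp$ of subgroups. Let $k\geq2$, and suppose that the restriction map
$$H^k(G;\zz G)\to\bigoplus_{P\in\cp}H^k(P;\zz G)$$
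is not injective. Then there is a constant $C$ with the following property. If $H\le G$ has finite index, and $Y$ is a finite $k$-dimensional simplicial complex with $\pi_1Y=H$ and $(k-1)$-connected universal cover, then
\begin{enumerate}
\item $Y$ has at least $C^{-1}[G:H]$ simplices of dimension $k$, and
\item $\omega(Y)^k\ge C^{-1}[G:H]$.
\end{enumerate}
\end{Theorem}

The closest earlier result is due to Lazarovich \cite{laz}. He showed that for a hyperbolic group the total number of simplices in a classifying space for $H$ is at least linear in the index, and deduced that isomorphic finite index subgroups have equal index. See \cite{lrs} for relatively hyperbolic groups. The total number of simplices gives no lower bound for $\omega$, which sees only top dimensional volume. Part (1) locates the simplices in a prescribed dimension. Its proof is short, and for torsion-free groups of dimension at least two it recovers this lower bound of Lazarovich.

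The hypothesis of Theorem \ref{t:general} fails for cusped hyperbolic manifolds in the relevant degree. For these a different argument gives constants which depend only on the dimension. Let $v_n$ be the supremum of the volumes of geodesic simplices in $\hh^n$.

\begin{Theorem}\label{t:cusped}
Let $M$ be a complete noncompact hyperbolic manifold of finite volume and dimension $n+1\geq3$, so that $\gdim(\pi_1M)=n$. Then
$$\frac{n}{2v_n}\vol(M)\le\omega(\pi_1M)^n\le C_n\vol(M).$$
\end{Theorem}

For a $3$-manifold the first inequality reads $\vol(M)\le\pi\,\omega(\pi_1M)^2$. This is an entropy version of Cooper's inequality \cite{cooper} between volume and presentation length.

When $k=2$, the complex $Y$ in Theorem \ref{t:general} is an arbitrary finite $2$-complex with fundamental group $H$. So part (1) says that the presentation length of $H$, in the sense of Delzant \cite{delzant}, grows linearly. In view of \cite{cooper,laz} one might expect this for every one-ended hyperbolic group. Our last theorem shows that it is false, so the cohomological hypothesis cannot be dropped.

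\begin{Theorem}\label{t:sublinear}
There is a torsion-free cocompact lattice $G<PU(3,1)$ with the following property. For each $\epsilon>0$ there are a finite index subgroup $H$ and a finite simplicial $2$-complex $Y$ with $\pi_1Y=H$, so that $Y$ has at most $\epsilon[G:H]$ triangles and $\omega(Y)^2\le\epsilon[G:H]$.
\end{Theorem}

We prove Theorem \ref{t:general} by playing two independent random objects against each other. The first is a cocycle representing a nonzero class in $H^k(G;\zz G)$. It is chosen so that any $k$-simplex, however large, is seen by a bounded expected number of its translates. The second is a complex through which $\widetilde Y$ factors, whose expected number of $k$-simplices per fundamental domain is controlled by $\ent(Y,g)^k\vol(Y,g)$. Every translate of the cocycle must see some simplex of this complex, and we count the incidences in two ways.

Several ingredients come from elsewhere. The use of compactly supported cohomology to force a complex to spread over the group is in \cite{laz}, and goes back to Bestvina and Mess \cite{bm}. The cocycle uses the random radii of Calinescu, Karloff and Rabani \cite{ckr}. The complex is obtained by applying a form of the randomized rounding of Kleinberg and Tardos \cite{kt} to Gromov's smoothing map \cite{gromov}. Random nerves were used by Sauer \cite{sauer} to bound $L^2$-Betti numbers.

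\section{Cocycles on hyperbolic groups}\label{s:cocycles}

In this section $G$, $\cp$ and $k$ are as in Theorem \ref{t:general}. Note that $G$ is torsion-free. Let $E$ be the universal cover of a fixed finite simplicial classifying space, so that $H^k(G;\zz G)=H^k_c(E)$ \cite[VIII.7]{brown}.

Let $\Delta$ be the complex whose simplices are all the nonempty finite subsets of $G$. We regard its points as finitely supported probability measures on $G$. The simplices of word diameter at most $D$ form a locally finite subcomplex $\Delta_D$. Two maps to $\Delta$ are \emph{close} if, at each point, the union of the supports of their values has uniformly bounded diameter. Fix an equivariant simplicial map $\iota:E\to\Delta$.

Cochains are alternating and integer valued. We call a $k$-cocycle $c$ on $\Delta$ \emph{essential} if its restriction to each $\Delta_D$ has finite support and $\iota^*c$ is nonzero in $H^k_c(E)$. If $c$ is essential, then so is each translate $gc$.

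\begin{Lemma}\label{l:detect}
Let $H$ and $Y$ be as in Theorem \ref{t:general}. Suppose that a map $\Psi:\widetilde Y\to\Delta$ is close to an $H$-equivariant map and has image in a subcomplex $\cn$. Then every essential $k$-cocycle $c$ is nonzero on some simplex of $\cn$.
\end{Lemma}

\begin{proof}
Since $\widetilde Y$ is $(k-1)$-connected, there is an $H$-equivariant map $j:E^{(k)}\to\widetilde Y$. By cocompactness $\Psi j$ is close to $\iota$. The straight line homotopy between them therefore lies in some $\Delta_D$ and is proper. The map $H^k_c(E)\to H^k_c(E^{(k)})$ is injective, so $\Psi j$ pulls $c$ back to a nonzero class. But $\Psi j$ factors through $\cn\cap\Delta_D$.
\end{proof}

\begin{Proposition}\label{p:cocycle}
There are a constant $C$ and essential $k$-cocycles $c_u$, for $u\in[0,1]$, so that if $u$ is chosen uniformly at random, then every $k$-simplex $\tau$ of $\Delta$ satisfies
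$$\sum_{g\in G}\pp\big(gc_u(\tau)\ne0\big)\le C.$$
\end{Proposition}

\begin{proof}
Let $X$ be the cusped graph of $(G,\cp)$ constructed by Groves and Manning \cite{gm}. If $\cp$ is empty, this is a Cayley graph. It is locally finite and hyperbolic, and $G$ acts freely on its vertex set $V\supset G$. Choose $\delta\geq1$ so that in any geodesic triangle, points with the same image in the comparison tripod are within distance $\delta$. Distances are measured in $X$. We write $|a|=d(1,a)$, and $(a|b)_x$ for the Gromov product, omitting $x$ when $x=1$.

\emph{Step 1: a finitely supported cocycle.} Let $d_0$ bound the diameters of the simplices in $\iota(E)$. Let $\crr$ be the Rips complex of $V$ with parameter $d_1\ge d_0+3\delta$. The sub-horoballs of $X$ below a large fixed depth are convex \cite[Lemma 3.26]{gm}. So for $d_1$ large, $\crr$ is contractible, and so is the full subcomplex on each of these sub-horoballs \cite[III.$\Gamma$.3.23]{bh}. Let $\mathcal A$ be the union of these subcomplexes. Then $G$ acts freely on $\crr$, the quotient $\mathcal A/G$ is a disjoint union of classifying spaces for the groups in $\cp$, and there are finitely many orbits of simplices outside $\mathcal A$.

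A nonzero class in the kernel of the restriction map is thus represented by an equivariant cocycle $C_k(\crr,\mathcal A)\to\zz G$. Taking the coefficient of $1\in G$ gives a finitely supported cocycle $c$ on $\crr$ with $\iota^*c\ne0$ in $H^k_c(E)$. Choose an integer $R$ so that $|a|<R$ for all vertices $a$ of all simplices in the support of $c$.

Since $\crr$ is contractible, $c$ is the coboundary of some cochain. Extend that cochain by zero to the full simplex on $V$, and let $\tilde c$ be its coboundary. This is a cocycle extending $c$.

\emph{Step 2: a random retraction.} Choose a geodesic from $1$ to each $a\in V$, and let $p(a)$ be its vertex at distance $\min(|a|,R)$ from $1$. Comparison with the tripod gives $d(pa,pb)\le d(a,b)+\delta$, and $d(pa,pb)\le\delta$ when $(a|b)\ge R$.

For small $\epsilon>0$, the usual chain construction (see \cite[III.H.3]{bh}) gives a metric $\rho$ on $V$ with
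$$\tfrac14e^{-\epsilon(a|b)}\le\rho(a,b)\le e^{-\epsilon(a|b)}\qquad (a\ne b).$$
Put $r=e^{-\epsilon R}/8$. Then $0<\rho(a,b)\le2r$ implies $(a|b)\ge R$. The vertices $z_1,\dots,z_m$ of a large ball about $1$ are $r$-dense in $(V,\rho)$. Define $q_u(a)$ to be the first $z_i$ with $\rho(a,z_i)\le(1+u)r$, and put $\pi_u=p\circ q_u$. If $q_u(a)\ne q_u(b)$, then $(1+u)r$ lies between $\rho(a,z_i)$ and $\rho(b,z_i)$ for some $i$. Hence
\begin{equation}\label{e:cut}
\pp(\pi_ua\ne\pi_ub)\le (m/r)\,e^{-\epsilon(a|b)}.
\end{equation}

If $|a|<R$, then $q_u(a)=a$ and $\pi_u(a)=a$. If $|a|\ge R$, then $(a|q_ua)\ge R$, so $|\pi_ua|=R$ and $d(\pi_ua,pa)\le\delta$. It follows that $d(\pi_ua,\pi_ub)\le d(a,b)+3\delta$ always, and that $d(\pi_ua,\pi_ub)\le3\delta$ when $(a|b)\ge R$.

Let $c_u$ be the restriction of $\pi_u^*\tilde c$ to $\Delta$. For a simplex $\tau=\{a_0,\dots,a_k\}$ we claim:
\begin{enumerate}[(a)]
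\item If $\tau$ has diameter at most $d_0$, then $c_u(\tau)=c(\tau)$.
\item If $(a_i|a_j)\ge R$ for all $i\ne j$, then $c_u(\tau)=0$.
\item For any $i\ne j$ we have $\pp(c_u(\tau)\ne0)\le(m/r)e^{-\epsilon(a_i|a_j)}$.
\end{enumerate}
In (a) and (b), $\pi_u\tau$ is a simplex of $\crr$. In (a), either $\pi_u$ fixes each $a_i$, or both $\tau$ and $\pi_u\tau$ have a vertex at distance at least $R$ from $1$, and then $c$ vanishes on both. In (b), the vertices of $\pi_u\tau$ are at distance $R$ from $1$, so $c$ vanishes on it. Claim (c) follows from \eqref{e:cut}, because an alternating cochain vanishes when two of its arguments agree.

By (b), $c_u$ has finite support on each $\Delta_D$. By (a), $\iota^*c_u=\iota^*c$. So $c_u$ is essential.

\emph{Step 3: summing over translates.} For $gc_u$, claims (b) and (c) hold with Gromov products based at $g$. Put $R'=R+\delta+1$. By (b), a group element $g$ contributes to the sum only if it lies within $R'$ of a vertex $x$ on one of the geodesics $[a_i,a_j]$.

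Fix $i\ne j$. Since $k\geq2$, we can fix a third vertex $a_l$. Let $w$ be the point of $[a_i,a_j]$ at distance $(a_j|a_l)_{a_i}$ from $a_i$, and hence at distance $(a_i|a_l)_{a_j}$ from $a_j$. The Gromov product is $1$-Lipschitz in its basepoint. So if $x$ lies between $a_i$ and $w$, then
$$(a_j|a_l)_g\ge (a_j|a_l)_{a_i}-d(a_i,x)-R'=d(x,w)-R'.$$
If $x$ lies between $w$ and $a_j$, the same bound holds for $(a_i|a_l)_g$. By (c), the contribution of $g$ is at most a constant times $e^{-\epsilon d(x,w)}$.

The number of $g\in G$ within $R'$ of a given $x$ is at most the size of the ball of radius $2R'$ about $1$. Summing the geometric series along each of the $\binom{k+1}2$ geodesics gives a bound independent of $\tau$.
\end{proof}

\section{Random nerves}\label{s:nerves}

The next statement uses no hyperbolicity. We write $\Delta(H)$ for the full simplex on a group $H$. If $H$ is torsion-free, it acts freely on the simplices of $\Delta(H)$.

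\begin{Proposition}\label{p:nerve}
Let $(Y,g)$ be a finite piecewise Riemannian complex of dimension $k$ with torsion-free fundamental group $H$, and let $s>\ent(Y,g)$. There is a random subcomplex $\cn$ of some $\Delta_D(H)$, with $H$-invariant law, so that:
\begin{enumerate}
\item Almost surely $\dim\cn\le k$, and there is a map $\Psi:\widetilde Y\to\cn$ which is close to an equivariant map.
\item If $\tau$ runs over representatives for the orbits of $k$-simplices, then
$$\sum_\tau\pp(\tau\in\cn)\le s^k\vol(Y,g).$$
\end{enumerate}
\end{Proposition}

\begin{proof}
Fix $y_0\in\widetilde Y$ and $\sigma$ with $\ent(Y,g)<\sigma<s$. For $\gamma\in H$ set
$$w_\gamma(y)=\max\big(e^{-\sigma d(y,\gamma y_0)}-e^{-\sigma R},0\big),\qquad W=\sum_\gamma w_\gamma .$$
As $R\to\infty$, $W$ increases to $W_\infty=\sum_\gamma e^{-\sigma d(\cdot,\gamma y_0)}$. The convergence is uniform, since these functions are continuous and $H$-invariant. Also $\sum_\gamma|dw_\gamma|\le\sigma W_\infty$ almost everywhere on the $k$-cells. We may therefore fix $R$ so that $W>0$ and
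\begin{equation}\label{e:lip}
\sum_\gamma|dw_\gamma|\le sW.
\end{equation}
The weights $w_\gamma/W$ define an equivariant map $\Phi$ from $\widetilde Y$ to some $\Delta_D(H)$.

Let $T_\gamma$, for $\gamma\in H$, be independent exponential random variables of mean one. Put $\mu(y)=\max_\gamma w_\gamma(y)/T_\gamma$. Let $\cn$ consist of the simplices $\tau$ for which there is a point $y$ at which every $\gamma\in\tau$ attains this maximum.

Each point has a neighborhood on which, for all sufficiently small $\eta>0$, the set $\{\gamma:w_\gamma/T_\gamma>(1-\eta)\mu\}$ is a simplex of $\cn$. So we can choose a continuous function $\eta:\widetilde Y\to(0,1)$ for which this holds everywhere. The positive parts of $w_\gamma/T_\gamma-(1-\eta)\mu$, after normalizing, define $\Psi:\widetilde Y\to\cn$. The support of $\Psi(y)$ lies in that of $\Phi(y)$, so the two maps are close.

For a simplex $\tau$, write $w_\tau$ and $T_\tau$ for the vectors indexed by its vertices. Then $\tau\in\cn$ exactly when there is a pair $(y,t)\in\widetilde Y\times(0,\infty)$ with
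$$T_\tau=t\,w_\tau(y),\qquad T_\gamma\ge t\,w_\gamma(y)\ \text{ for }\gamma\notin\tau .$$
The map $(y,t)\mapsto t\,w_\tau(y)$ is locally Lipschitz on a complex of dimension $k+1$. If $\dim\tau>k$, its image is a null set. This proves (1).

If $\dim\tau=k$, this map has Jacobian $t^k|\det(w_\tau,dw_\tau)|$. Apply the area formula with the $T_\gamma$, $\gamma\notin\tau$, held fixed, and then average over these. The density of $T_\tau$ at $t\,w_\tau(y)$, multiplied by the probability of the inequalities, is $e^{-tW(y)}$. Hence
$$\pp(\tau\in\cn)\le\int_{\widetilde Y}\int_0^\infty e^{-tW}t^k|\det(w_\tau,dw_\tau)|\,dt\,dy
=k!\int_{\widetilde Y}\frac{|\det(w_\tau,dw_\tau)|}{W^{k+1}}\,dy .$$

Expand the determinant along its first column and use Hadamard's inequality. Summing over all $k$-simplices and using \eqref{e:lip}, we get
$$\sum_\tau|\det(w_\tau,dw_\tau)|\le\sum_\tau\sum_{\gamma\in\tau}w_\gamma\prod_{\gamma'\in\tau\setminus\{\gamma\}}|dw_{\gamma'}|\le\frac{W}{k!}\Big(\sum_\gamma|dw_\gamma|\Big)^k\le\frac{s^kW^{k+1}}{k!}.$$
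Summing the integrals over $\widetilde Y$ for one $\tau$ in each orbit is the same as integrating the sum over all $\tau$ on a fundamental domain. This proves (2).
\end{proof}

\section{$\omega(H)$}

\subsection{Linear growth for hyperbolic groups}

\begin{proof}[Proof of Theorem \ref{t:general}]
Let $\cn\subset\Delta$ be a random subcomplex with $H$-invariant law, which almost surely receives a map $\Psi$ as in Lemma \ref{l:detect}. Choose $u$ independently of $\cn$. For each $g\in G$ the cocycle $gc_u$ is nonzero on some simplex of $\cn$. So, if $\tau$ runs over representatives for the $H$-orbits of $k$-simplices,
$$1\le\sum_\tau\sum_{h\in H}\pp(h\tau\in\cn)\,\pp\big(gc_u(h\tau)\ne0\big)
=\sum_\tau\pp(\tau\in\cn)\sum_{h\in H}\pp\big(h^{-1}gc_u(\tau)\ne0\big).$$
Now sum over representatives $g$ for the cosets $H\backslash G$. The products $h^{-1}g$ run over $G$ once, and Proposition \ref{p:cocycle} gives
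\begin{equation}\label{e:count}
[G:H]\le C\sum_\tau\pp(\tau\in\cn).
\end{equation}

For (1), let $\cn$ be the image of any equivariant simplicial map $\widetilde Y\to\Delta$. The sum in \eqref{e:count} is then at most the number of $k$-simplices of $Y$.

For (2), take any piecewise Riemannian metric on $Y$ and any $s$ greater than its entropy, and let $\cn$ be given by Proposition \ref{p:nerve}. We obtain $[G:H]\le Cs^k\vol(Y)$. Now let $s$ decrease to the entropy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The group $G$ has a finite classifying space and $\cd(G)=n$, so $H^n(G;\zz G)\ne0$ \cite[VIII.6.7]{brown}. Each finite index subgroup $H$ has $\cd(H)=\gdim(H)=n$. The lower bound follows by applying Theorem \ref{t:general}(2), with $k=n$, to the $n$-dimensional classifying spaces of $H$. The upper bound is \eqref{e:upper}.
\end{proof}

\subsection{Entropy of cusped hyperbolic manifolds}

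Write $M=\hh^{n+1}/G$, and use ``area'' for $n$-dimensional measure.

\begin{proof}[Proof of the lower bound in Theorem \ref{t:cusped}]
Let $(Y,g)$ be a finite $n$-dimensional classifying space for $G$, let $s>\ent(Y,g)$, and take $\cn$ and $\Psi$ from Proposition \ref{p:nerve}. Fix $o\in\hh^{n+1}$. Map $\cn$ to $\hh^{n+1}$ by sending a measure $\sum p_\gamma\gamma$ to the normalization of $\sum p_\gamma\gamma o$ in the hyperboloid model. The image $S$ is a locally finite union of geodesic simplices of dimension at most $n$. If $\Omega$ is a fundamental domain for $G$, then
\begin{equation}\label{e:area}
\mathbb E\,\area(S\cap\Omega)\le v_ns^n\vol(Y,g).
\end{equation}

We claim that each component $U$ of $\hh^{n+1}\setminus S$ has at most one limit point at infinity. Let $Z$ be the complement of an invariant family of disjoint open horoballs at the parabolic points. Then $G$ acts cocompactly on $Z$, and there is an equivariant map $Z\to\widetilde Y$. Composing with $\Psi$ gives a map $\psi:Z\to S$ which moves points a bounded distance. Let $r:\hh^{n+1}\to Z$ be the retraction which pushes each horoball to its boundary.

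Suppose that $U$ has distinct limit points $\xi$ and $\xi'$. Choose a hyperplane $\Pi$ separating them, whose boundary contains no parabolic point. In the ball model, only finitely many of the horoballs have Euclidean diameter above any given positive number. So $\psi r|_\Pi$ extends continuously to the closed disc $\overline\Pi$, by the identity on $\partial\Pi$. The image is compact and misses $\xi$ and $\xi'$. By mod $2$ intersection numbers, it meets every path from $\xi$ to $\xi'$ through the open ball. However, such a path can be made from a path in $U$ and two arbitrarily short Euclidean segments. This contradiction proves the claim.

Assign a point $\xi(U)$ at infinity to each component $U$. If $U$ is unbounded, use its limit point. If $U$ is bounded, choose $\xi(U)$ at random from the visual measure at its circumcenter. Move each $x\in U$ along the geodesic directed away from $\xi(U)$. By the claim it reaches $S$, and we let $f(x)$ be the first point where it does so.

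Consider the upper half space model with $\xi(U)=\infty$. The points of $U$ which $f$ sends to a set $A\subset S$ lie vertically above $A$, so they have volume at most $\area(A)/n$. Near almost every one of its points, $S$ is a piece of a hyperplane, and each of its two sides belongs to a single component. Thus $\vol(f^{-1}A)\le\frac2n\area(A)$ for all Borel sets $A\subset S$.

The law of $f$ is $G$-invariant. Hence $\Omega\cap f^{-1}(\gamma\Omega)$ and $\gamma^{-1}\Omega\cap f^{-1}(\Omega)$ have the same expected volume. Summing over $\gamma$ and using \eqref{e:area},
$$\vol(M)=\mathbb E\,\vol(f^{-1}\Omega)\le\tfrac2n\,v_ns^n\vol(Y,g).$$
Now let $s$ decrease to the entropy.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{t:cusped}]
Let $\epsilon$ be a Margulis constant for dimension $n+1$. Let $A$ be a maximal $\epsilon$-separated subset of the thick part, which consists of the points with no essential loop shorter than $\epsilon$. Put $t(x)=d(x,A)$. We first show that
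\begin{equation}\label{e:thin}
\int_Me^t\le 2e^\epsilon\vol(M).
\end{equation}

On the thick part $t\le\epsilon$. Each component of the thin part is a cusp or a tube. It is swept out by geodesics which issue from the cusp point, or orthogonally from the core, and which end on the thick part. If $\ell$ is the distance along such a geodesic to its outer end, then $t\le\ell+\epsilon$. The volume element along it is $J(\ell)\,d\ell$ with $e^{n\ell}J(\ell)$ nonincreasing. For a tube this holds because $(n-1)\coth\varrho+\tanh\varrho\ge n$ at distance $\varrho$ from the core. So the mean of $e^\ell$ along each of these geodesics is at most $n/(n-1)\le2$, which gives \eqref{e:thin}.

The preimage of $A$ in $\hh^{n+1}$ is $\epsilon$-separated. Its Voronoi cells are finite sided convex polyhedra, whose ideal points are parabolic. On a cell, the vector field $\nabla\cosh t$ has divergence $(n+1)\cosh t$. Its normal component on a face is the hyperbolic sine of the distance from the center to the hyperplane of that face, so it is at least $\sinh(\epsilon/2)$. By the divergence theorem and \eqref{e:thin}, the faces have total area at most $C_n'\vol(M)$ in $M$.

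Remove cusp neighborhoods so deep that their boundaries have total area at most $\vol(M)$ and meet the cells only in vertical prisms. This leaves a compact core divided into balls. Collapse the balls one at a time through free faces, starting from the boundary. After triangulating, we obtain an $n$-dimensional classifying space $Y\subset M$ of area at most $(C_n'+1)\vol(M)$. The inclusion $\widetilde Y\to\hh^{n+1}$ is $1$-Lipschitz, so the induced metric has entropy at most $n$.
\end{proof}

\subsection{Sublinear growth in low degree}

\begin{Proposition}\label{p:sparse}
Suppose that $G$ maps onto $\zz^2$, and that the kernel $N$ is infinite, finitely presented and residually finite. Then the conclusion of Theorem \ref{t:sublinear} holds for $G$.
\end{Proposition}

\begin{proof}
Let $s,t\in G$ map to a basis of $\zz^2$. Let $F=N\rtimes\langle s\rangle$, and let $\phi$ be the automorphism of $F$ given by conjugation by $t$. Take a finite presentation complex $Q$ for $F$, with $s$ among the generators. For each generator $e$ choose a nonempty word $f(e)$ representing $\phi(e)$, and let $\lambda\geq2$ bound their lengths. Adding an edge $t$ and cells $tet^{-1}f(e)^{-1}$ to $Q$ gives a presentation complex $B$ for $G$. For a word $w$ of length $L$, the loop $t^\ell wt^{-\ell}f^\ell(w)^{-1}$ bounds a disc diagram over $B$ with $\ell$ rows and at most $\lambda^\ell L$ cells.

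Fix a large integer $\ell$. Choose a characteristic subgroup $N'\le N$ of finite index $d\ge\lambda^\ell$. Choose generators for $N'$ and coset representatives for $N'$ in $N$, and let $m$ be at least the sum of all their word lengths. Put
$$F_j=\phi^{j\ell}\big(N'\langle s^m\rangle\big).$$
Each $F_j$ has index $dm$ in $F$. It is generated by $N'$ and an element $xs^m$, where $x$ is one of the coset representatives. So $F_j$ has a generating set of total length at most $2m$, although its index is $d$ times larger than $m$. Since $F$ has only finitely many subgroups of index $dm$, we have $F_r=F_0$ for some $r\geq1$. Let $H=F_0\rtimes\langle t^{\ell r}\rangle$, which has index $dm\ell r$ in $G$.

For $j\in\zz/r$ let $Q_j$ be the based cover of $Q$ corresponding to $F_j$. Join the basepoint of $Q_{j+1}$ to that of $Q_j$ by an arc labelled $t^\ell$. For each of the short generators $w$ of $F_j$, attach the disc diagram above, with $w$ in $Q_j$ and $f^\ell(w)$ in $Q_{j+1}$. Call the result $Y$. By van Kampen's theorem, $\pi_1Y$ is the fundamental group of a circle of groups $F_j$ joined by the isomorphisms $\phi^\ell$. The natural map $Y\to B$ therefore identifies $\pi_1Y$ with $H$.

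If $Q$ has $b$ two-cells, then the number of two-cells of $Y$ is at most
$$r\,(b\,dm+2m\lambda^\ell)\le (b+2)\,rdm=(b+2)[G:H]/\ell .$$
The map $Y\to B$ is a homeomorphism on each open cell. After two barycentric subdivisions both complexes are simplicial, and the number of two-cells has been multiplied by at most a constant depending on $B$. Fix a piecewise Euclidean metric on $B$ and pull it back to $Y$. The map is then $1$-Lipschitz and $\pi_1$-injective, so $Y$ has entropy at most that of $B$. Hence both the number of triangles and $\omega(Y)^2$ are at most $C[G:H]/\ell$, with $C$ independent of $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sublinear}]
We use two results from the work of Llosa Isenrich and Py \cite{lp}. First, there is a closed complex hyperbolic manifold of complex dimension $3$ which carries a holomorphic one-form $\alpha$ with finitely many zeros. Second, the class of the real part of any such form lies in the homotopical invariant $\Sigma^2(G)$ of the fundamental group $G$.

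Applying this to the nonzero complex multiples of $\alpha$, we get a plane in $H^1(G;\rr)$ whose unit circle lies in $\Sigma^2(G)$. By Renz's theorems \cite{renz}, $\Sigma^2(G)$ is open, and a map $G\to\zz^2$ has finitely presented kernel if its circle of characters lies in $\Sigma^2(G)$. So a nearby rational plane gives a surjection $G\to\zz^2$ with finitely presented kernel; see also \cite{lp2}. The kernel is infinite because $G$ is not virtually abelian, and residually finite because $G$ is linear. Now apply Proposition \ref{p:sparse}.
\end{proof}

\begin{Remark}
Suppose that $G$ is hyperbolic relative to subgroups of cohomological dimension less than $n$, and that $G$ has a finite classifying space with $\gdim(G)=\cd(G)=n\geq2$. Then the restriction map in Theorem \ref{t:general} is zero in degree $n$, so the conclusion of Theorem \ref{t:main} holds for $G$.
\end{Remark}

\begin{Remark}
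Our results do not characterize linear growth for all relatively hyperbolic groups. When the restriction map is injective we have treated only hyperbolic manifolds. They also do not address the vanishing question for general Artin groups raised in \cite{hs}.
\end{Remark}

\end{document}
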